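\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\cK}{\mathcal{K}}

\title{On the abundance theorem under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the abundance theorem is uniform for compact K\"ahler manifolds
whose Ricci curvature is bounded below and whose diameter is bounded above,
with no assumption on the volume.
A fixed multiple of a nef canonical divisor is free, the canonical models form
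a bounded family, and collapsed limits have dimension at least twice the
Kodaira dimension.
A non-uniruled manifold of almost nonnegative Ricci curvature is Calabi--Yau.
\end{abstract}

\section{Introduction}

By a theorem of Nakayama \cite{Nakayama}, for which Kawamata \cite{Kawamata}
gave a short proof, numerical Kodaira dimension zero implies Kodaira dimension
zero.
Proofs of the full abundance conjecture appeared in 2026, for projective
varieties \cite{OA1,HJL} and for K\"ahler spaces \cite{OA3,OA4}, together with
a proof of the effective Iitaka fibration conjecture \cite{OA2}.

These results do not say which multiple of a nef canonical divisor is free.
The dimension alone cannot determine it: on a minimal elliptic surface, a
positive integer $m$ for which $mK_X$ is free is divisible by the multiplicity
of each multiple fiber.
We show that two coarse Riemannian bounds are sufficient.
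Let $\cK(n,D)$ be the class of compact connected K\"ahler manifolds
$(X,\omega)$ of dimension $n$ such that
\[
\Ric(\omega)\ge-\omega,\qquad \operatorname{diam}(X,\omega)\le D .
\]
The class $[\omega]$ need not be rational, and the volume may be arbitrarily
small.

\begin{Thm}\label{main}
There are positive integers $m$ and $N$, depending only on $n$ and $D$, such
that the following hold for every non-uniruled $(X,\omega)\in\cK(n,D)$.

(1) If $K_X$ is nef, then $mK_X$ is generated by global sections.
In general, $mK_{X'}$ is Cartier and generated by global sections on every good
minimal model $X'$ of $X$.

(2) The ring $\bigoplus_{j\ge0}H^0(X,jmK_X)$ is generated by at most $N$
elements of degree $j=1$.

(3) The canonical model of $X$ belongs to a bounded family, and the Iitaka
volume of $K_X$ belongs to a finite set, both depending only on $n$ and $D$.
\end{Thm}

The second theorem describes the Kodaira dimension in metric terms.
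A Gromov--Hausdorff limit $Z$ of members of $\cK(n,D)$ has an
\emph{essential dimension} $e$: at almost every point of $Z$, every tangent
cone is $\mathbf{R}^e$ \cite{CN}.

\begin{Thm}\label{collapse}
Let $(X_i,\omega_i)\in\cK(n,D)$ converge to $Z$, and assume that
$\kappa(X_i)\ge k$ for all $i$.
Then the essential dimension of $Z$ is at least $2k$.
\end{Thm}

The complex structure and the topology of $X_i$ may vary with $i$.
The bound is attained on every projective manifold $X$ with $K_X$ nef.
Indeed, by Fu, Guo and Song \cite{FGS}, the solutions of
$\Ric(\omega_t)=-\omega_t+t\omega$ have bounded diameter as $t\to0$, and their
limits contain an open subset which is a manifold of real dimension
$2\kappa(X)$.
Thus $2\kappa(X)$ is the least dimension to which such an $X$ can collapse
under our two bounds.

In the case $\nu=0$ we obtain a gap theorem.

\begin{Thm}\label{gap}
There is a number $\epsilon(n)>0$ with the following property.
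Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and diameter
at most $1$, such that $\Ric(\omega)\ge-\epsilon(n)\,\omega$.
If $X$ is not uniruled, then $K_X$ is torsion, so that $X$ carries a Ricci-flat
K\"ahler metric.
In general, the maximal rationally connected quotient of $X$ has Kodaira
dimension zero.
\end{Thm}

In Riemannian geometry, Anderson \cite{Anderson} constructed almost Ricci-flat
manifolds of bounded diameter which carry no Ricci-flat metric.
We do not decide whether a uniruled manifold can have a K\"ahler metric with
$|\Ric|$ and diameter both arbitrarily small in the scale invariant sense,
that is, with $|\Ric|\cdot\operatorname{diam}^2$ arbitrarily small.

Earlier diameter estimates \cite{FGS,GPSS} deduce metric bounds from
complex geometric data. Our theorems go in the opposite direction.
We use the abundance and effective Iitaka theorems as inputs, in the form
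stated in Section~3, and we do not reprove them.
At present they are available as preprints, and our constants are not explicit.

The link between the metric and the canonical ring is a uniform bound for
Tian's $\alpha$-invariant \cite{Tian}.
It is proved in Section~2 as a tool, and we claim no priority for it.
The behavior of volume forms along geodesics, which we use there, was studied
by Berndtsson \cite{Berndtsson}.
Our count of sections refines the method of P.~Li \cite{Li} and of Colding and
Minicozzi \cite{CM}.
The passage from $\alpha$-invariants to local volumes and Cartier indices
follows Blum and Jonsson \cite{BJ} and Han, Qi and Zhuang \cite{HQZ}; here it
is applied to the base of the Iitaka fibration.

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\Delta=\tr_\omega dd^c$,
$\omega_u=\omega+dd^cu$, $V=\int_X\omega^n$ and $\mu=\omega^n/V$.
The plurigenera are denoted by $P_m$.
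Positive constants $c,C$ depend only on $n$ and $D$, and may change from line
to line.

\section{Exponential integrability}

Throughout this section $(X,\omega)\in\cK(n,D)$.

\begin{Lem}\label{harnack}
Let $y\ge0$ be a smooth function such that $\Delta y\le y+b$ for a constant
$b\ge0$. Then $\int y\,d\mu\le C(\min y+b)$.
\end{Lem}

\begin{proof}
The function $e^{-t}e^{t\Delta}(y+b)$ is nonincreasing in $t$, hence
$e^{\Delta}(y+b)\le e\,(y+b)$.
The heat kernel with respect to $\mu$ has mean $1$.
By the Harnack inequality of Li and Yau \cite{LY}, it is therefore at least $c$
at time $1$.
So $c\int y\,d\mu\le e\,(y+b)$ at every point.
\end{proof}

A smooth $\omega$-plurisubharmonic function $\varphi$ satisfies
$\Delta(-\varphi)\le n$. Hence
\begin{equation}\label{mean}
\int(-\varphi)\,d\mu\le C\qquad\text{if }\max\varphi=0 .
\end{equation}

\begin{Prop}\label{osc}
Let $u$ be a smooth function such that $\omega_u>0$, and put
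$\Lambda=\max\log(\omega_u^n/\omega^n)\ge0$.
Then $\max u-\min u\le C(1+\Lambda)$.
\end{Prop}

\begin{proof}
We normalize $\max u=0$ and put $M=-\min u$. Let $0<\epsilon<1$.
By a theorem of Chen \cite{Chen}, there is a smooth path of K\"ahler potentials
$\varphi=\varphi_t$, $0\le t\le1$, such that $\varphi_0=0$, $\varphi_1=u$ and
\begin{equation}\label{geodesic}
(\ddot\varphi-|\partial\dot\varphi|^2_{\omega_\varphi})\,\omega_\varphi^n
=\epsilon\,\omega^n .
\end{equation}
We write $t=\tau+\bar\tau$ for a complex variable $\tau$, and consider the form
$\Omega=\omega+dd^c\varphi$ on the product of $X$ and the strip $0\le t\le1$.
Equation (\ref{geodesic}) says that $\Omega$ is a K\"ahler form, and that
$\det\Omega=\epsilon\det\omega$ in product coordinates.
Putting $F=\log(\omega_\varphi^n/\omega^n)$, we obtain
\[
\Ric(\Omega)=\Ric(\omega)\ge-\omega,\qquad |d\tau|^2_\Omega=e^F/\epsilon .
\]
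The Bochner formula for the holomorphic form $d\tau$ gives
$\Delta_\Omega F\ge\Ric(\Omega)(v,\bar v)$, where $v$ is the unit vector dual
to $d\tau$. Thus $\Delta_\Omega F\ge-\tr_\Omega\omega$.
Since $\Delta_\Omega\varphi=n+1-\tr_\Omega\omega$, we have
\begin{equation}\label{bochner}
\Delta_\Omega(F-\varphi)\ge-(n+1).
\end{equation}

The function $\varphi+Mt+\epsilon t(1-t)$ is nonnegative for $t=0$ and $t=1$.
At an interior minimum we would have
$\Omega\ge\omega+2\epsilon\sqrt{-1}\,d\tau\wedge d\bar\tau$, which contradicts
$\det\Omega=\epsilon\det\omega$. Therefore
\begin{equation}\label{barrier}
\varphi\ge-Mt-\epsilon t(1-t).
\end{equation}

Next we consider
\[
H=F-\varphi-(\Lambda+M)t-t(1-t).
\]
It vanishes for $t=0$ and is nonpositive for $t=1$.
By (\ref{bochner}) we have $\Delta_\Omega H\ge2e^F/\epsilon-(n+1)$.
At an interior maximum it follows that $e^F\le(n+1)\epsilon/2$, and then
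(\ref{barrier}) gives $H\le\log((n+1)\epsilon/2)+M+1$.
We choose $\epsilon$ so small that this number is negative.
Then $H\le0$ everywhere.
Differentiating at $t=0$, we find that $x=\dot\varphi_0$ satisfies
\[
\Delta x\le x+\Lambda+M+1 .
\]

We have $x\ge-M-\epsilon$ by (\ref{barrier}), and $x\le u$ because
$\ddot\varphi>0$.
Thus $y=x+M+\epsilon$ satisfies $0\le\min y\le\epsilon$ and
$\Delta y\le y+\Lambda+1$. By Lemma~\ref{harnack},
\begin{equation}\label{upper}
\int y\,d\mu\le C(1+\Lambda).
\end{equation}

Finally we use the energy
\[
E(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\varphi\,
\omega_\varphi^j\wedge\omega^{n-j}.
\]
Its derivative along the path is $V^{-1}\int\dot\varphi\,\omega_\varphi^n$, and
its second derivative is $\epsilon$ by (\ref{geodesic}).
Hence $\int x\,d\mu=E(u)-\epsilon/2$.
We estimate the term $j=0$ of $E(u)$ by (\ref{mean}), and the other terms by
$u\ge-M$. This gives $E(u)\ge-(C+nM)/(n+1)$, so that
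\[
\int y\,d\mu\ge M+E(u)\ge\frac{M-C}{n+1}.
\]
Comparing with (\ref{upper}), we conclude that $M\le C(1+\Lambda)$.
\end{proof}

\begin{Prop}\label{skoda}
There is a number $\alpha=\alpha(n,D)>0$ such that
$\int e^{-\alpha\varphi}d\mu\le C$ for every $\omega$-plurisubharmonic function
$\varphi$ with $\sup\varphi=0$.
\end{Prop}

\begin{proof}
By decreasing approximation \cite{BK}, we may assume that $\varphi$ is smooth.
Let $t>0$ be such that $v=\mu\{\varphi<-t-1\}$ is positive.
We take a smooth function $f_0:X\to[0,1]$ which is equal to $1$ where
$\varphi\le-t-1$ and to $0$ where $\varphi\ge-t$, and put
\[
f=\frac12\Bigl(1+\frac{f_0}{\int f_0\,d\mu}\Bigr).
\]
Then $0<f\le1/v$ and $\int f\,d\mu=1$.
By Yau's theorem, there is a smooth $u$ such that $\omega_u>0$,
$\omega_u^n=f\omega^n$ and $\min u=0$.
With $T=\sum_{j=0}^{n-1}\omega_u^j\wedge\omega^{n-1-j}$, we have
\[
\int(-\varphi)(\omega_u^n-\omega^n)=\int u\,(-dd^c\varphi)\wedge T
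\le\int u\,\omega\wedge T\le nV\max u .
\]
By (\ref{mean}) and Proposition~\ref{osc},
\[
t/2\le\int(-\varphi)f\,d\mu\le C(1+\log(1/v)).
\]
Thus $v\le Ce^{-ct}$, and any $\alpha<c$ has the required property.
\end{proof}

We measure sections of $mK_X$ by the norm induced from $\omega$.
For a nonzero section $s$ we have
\begin{equation}\label{lelong}
dd^c\log|s|^2\ge m\Ric(\omega)\ge-m\omega .
\end{equation}
So Proposition~\ref{skoda} applies to $\frac1m\log|s|^2$, and gives
\begin{equation}\label{sections}
\int|s|^{-2\alpha/m}d\mu\le C\qquad\text{if }\max|s|=1 .
\end{equation}
In particular, $(X,\alpha\Gamma)$ is KLT for every effective $\Q$-divisor
$\Gamma\sim_{\Q}K_X$.

\section{Plurigenera}

By a \emph{good minimal model} of a compact K\"ahler manifold $X$ we mean a
normal compact K\"ahler variety $X'$ with terminal singularities,
bimeromorphic to $X$, such that $K_{X'}$ is semiample.
We quote the following results.

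\begin{enumerate}
\item[(A)] A non-uniruled compact K\"ahler manifold $X$ has a good minimal
model, and $K_X$ is semiample if it is nef.
The projective case is \cite{OA1}.
The K\"ahler case combines \cite{Ou,OA3,OA4} with the minimal model program of
Hacon--Xie \cite{HX} and Hacon--Wang; see the introduction of \cite{AA}.

\item[(B)] There is an integer $m_0=m_0(n)>0$ such that $|m_0K_X|$ is nonempty
and defines the Iitaka fibration, for every projective manifold $X$ of
dimension at most $n$ with $\kappa(X)\ge0$ \cite[Theorem~1.1]{OA2}.

\item[(C)] A good minimal model has locally trivial deformations to projective
varieties which are arbitrarily close to it \cite{AA}.
Plurigenera are constant in a smooth family of compact K\"ahler manifolds
\cite{HL}.
\end{enumerate}

Statement (C) is needed only for non-projective manifolds.

\begin{Lem}\label{lower}
Let $X$ be a compact K\"ahler manifold of dimension at most $n$ with
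$\kappa(X)=k\ge0$. Then $P_{jm_0}(X)\ge\binom{j+k}{k}$ for all $j\ge1$.
\end{Lem}

\begin{proof}
If $X$ is projective, then $H^0(X,m_0K_X)$ contains $k+1$ algebraically
independent sections by (B), and we take the monomials in them.
In general, we deform a good minimal model as in (C).
A locally trivial family has a simultaneous resolution \cite{BL}, whose fibers
near the central one are K\"ahler.
Hence $X$ has the same plurigenera as some projective manifold of the same
dimension.
\end{proof}

We now bound the plurigenera from above by the local geometry of the metric.
We use the mean value inequality under a lower Ricci bound (see \cite{Libook}).
If $0<r\le2$, and $f\ge0$ is a Lipschitz function such that
$\Delta f\ge-\lambda r^{-2}f$ weakly, then
\begin{equation}\label{mvi}
f(y)\le\frac{C(n,\lambda)}{\mu(B(y,r))}\int_{B(y,r)}f\,d\mu .
\end{equation}
Let $\mathcal{N}(S,r)$ be the least number of balls of radius $r$ which cover a
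set $S$.

\begin{Prop}\label{count}
Let $(X,\omega)\in\cK(n,D)$, $x\in X$, $m\ge1$ and $0<\sigma\le1/16$.
Then there is a radius $\rho\in[\sigma^2,\sigma]$ such that
\[
P_m(X)\le C\,\mathcal{N}\bigl(B(x,\rho),\ \rho/(2\sqrt m)\bigr).
\]
\end{Prop}

\begin{proof}
We may assume that $h=P_m(X)$ is positive.
Let $s\in H^0(X,mK_X)$ satisfy $\max|s|=1$, and let $B=B(x,\rho)$ with
$\rho\le1/2$.
By (\ref{sections}) and Jensen's inequality,
\[
\int_B|s|^2d\mu\ge\mu(B)\bigl(\mu(B)/C\bigr)^{m/\alpha}.
\]
Since $\mu(B)\ge c\rho^{2n}$ by the Bishop--Gromov inequality, there is a
constant $C_1=C_1(n,D)>0$ such that
\begin{equation}\label{remez}
\int_{B(x,\rho)}|s|^2d\mu\ge\rho^{C_1m}.
\end{equation}

Let $d$ be the distance from $x$, and put $a=8C_1$.
We define Hermitian forms on $H^0(X,mK_X)$ by
\[
Q_\rho(s)=\int|s|^2(\rho^2+d^2)^{-am}d\mu .
\]
For a $Q_\rho$-orthonormal basis $s_1,\dots,s_h$, we put
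$b_\rho=\sum_j|s_j|^2(\rho^2+d^2)^{-am}$.
Then $\int b_\rho\,d\mu=h$.

We first find a radius at which half of this mass lies in $B(x,\rho)$.
Taking determinants in a fixed basis, we have
\[
-\rho\frac{d}{d\rho}\log\det Q_\rho=2amh\,\theta(\rho),\qquad
\theta(\rho)=\frac1h\int\frac{\rho^2}{\rho^2+d^2}\,b_\rho\,d\mu .
\]
If $\max|s|=1$, then $Q_\sigma(s)\le\sigma^{-2am}$, while
$Q_{\sigma^2}(s)\ge(2\sigma^4)^{-am}\sigma^{2C_1m}$ by (\ref{remez}).
With $\ell=\log(1/\sigma)\ge4\log2$, it follows that
\[
2amh\int_{\sigma^2}^{\sigma}\theta(\rho)\frac{d\rho}{\rho}
=\log\frac{\det Q_{\sigma^2}}{\det Q_\sigma}
\ge mh\bigl(2(a-C_1)\ell-a\log2\bigr)\ge\frac32\,amh\ell .
\]
So $\theta(\rho)\ge3/4$ for some $\rho\in[\sigma^2,\sigma]$.
Since $\rho^2/(\rho^2+d^2)\le1/2$ outside $B(x,\rho)$, we obtain
\begin{equation}\label{half}
\int_{B(x,\rho)}b_\rho\,d\mu\ge h/2 .
\end{equation}

By the Laplacian comparison theorem, $\Delta d^2\le C$ weakly, hence
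$\Delta\log(\rho^2+d^2)\le C\rho^{-2}$.
Together with (\ref{lelong}), this shows that the function
$f=|s|^2(\rho^2+d^2)^{-am}$ satisfies $\Delta f\ge-Cm\rho^{-2}f$ for every
section $s$.
Now $b_\rho(y)$ is the maximum of $f(y)$ over the sections with $Q_\rho(s)=1$.
Applying (\ref{mvi}) with $r=\rho/\sqrt m$, we get
$b_\rho(y)\le C/\mu(B(y,r))$.

A ball $B'$ of radius $r/2$ is contained in $B(y,r)$ for each $y\in B'$.
Therefore $\int_{B'}b_\rho\,d\mu\le C$.
The assertion follows from (\ref{half}) by summing over a covering of
$B(x,\rho)$.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{collapse}]
Let $e$ be the essential dimension.
We take a point $z\in Z$ at which every tangent cone is $\mathbf{R}^e$, and
points $x_i\in X_i$ converging to $z$.
We fix $j\ge1$ and put $m=jm_0$.
The rescalings of $Z$ at $z$ converge to $\mathbf{R}^e$, so there is a number
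$\sigma\le1/16$ such that
\[
\mathcal{N}\bigl(B(z,2\rho),\ \rho/(4\sqrt m)\bigr)\le Cm^{e/2}
\qquad\text{for all }0<\rho\le\sigma .
\]
For large $i$, the Gromov--Hausdorff convergence gives
\[
\mathcal{N}\bigl(B(x_i,\rho),\ \rho/(2\sqrt m)\bigr)\le Cm^{e/2}
\qquad\text{for all }\rho\in[\sigma^2,\sigma].
\]
By Lemma~\ref{lower} and Proposition~\ref{count},
\[
\binom{j+k}{k}\le P_m(X_i)\le C(jm_0)^{e/2}.
\]
The constant $C$ does not depend on $j$. Hence $e\ge2k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Suppose that $\Ric(\omega)\ge-\epsilon\omega$ with $0<\epsilon\le1$.
Then $(X,\omega)\in\cK(n,1)$.
If $X$ is not uniruled, there is a nonzero $s\in H^0(X,m_0K_X)$ by (A) and
Lemma~\ref{lower}.
By the first inequality of (\ref{lelong}), the function
$(m_0\epsilon)^{-1}\log|s|^2$ is $\omega$-plurisubharmonic.
If $\epsilon\le\alpha(n,1)/m_0$, then $|s|^{-2}$ is integrable by
Proposition~\ref{skoda}, so $s$ has no zeros.
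Thus $m_0K_X$ is trivial, and Yau's theorem provides a Ricci-flat metric.

In general, let $W$ be a smooth K\"ahler model of the maximal rationally
connected quotient of $X$.
It is not uniruled \cite{GHS}, hence $\kappa(W)\ge0$ by (A).
The sections of $mK_W$ pull back to holomorphic covariant tensors $s$ on $X$ of
degree at most $nm$, and their values at a general point span a line.
The Bochner formula gives $\Delta|s|^2\ge-nm\epsilon|s|^2$.
If $nm\epsilon\le1$, then $|s|^2\le C_2\int|s|^2d\mu$ by (\ref{mvi}), where
$C_2$ depends only on $n$.
Since the values span a line, an orthonormal basis of these tensors satisfies
$\sum_j|s_j|^2\le C_2$. Integrating, we get $P_m(W)\le C_2$.

We take $m=jm_0$ for a fixed integer $j\ge C_2$, and require
$\epsilon\le1/(nm)$. Then $\kappa(W)=0$ by Lemma~\ref{lower}.
\end{proof}

For Theorem~\ref{main} we recall the local volume of a KLT pair $(Y,\Theta)$ of
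dimension $k$ at a closed point $y$.
It is
\[
\nvol(y,Y,\Theta)=\inf_w\ a_\Theta(w)^k\vol(w),
\]
where $w$ runs over the divisorial valuations with center $y$, the number
$a_\Theta(w)$ is the log discrepancy, and
\[
\vol(w)=\lim_{t\to\infty}k!\,t^{-k}\dim\bigl(\mathcal{O}_{Y,y}/\{w\ge t\}\bigr).
\]
The infimum over all real valuations centered at $y$ is the same \cite{LiXu}.
We have $\nvol(y,Y,\Theta)\le k^k$ \cite{LiuXu}.
For a crepant finite Galois cover by a KLT pair with only one point over $y$,
the local volume is multiplied by the degree \cite[Theorem~1.3]{XZ}.

By (\ref{sections}), Theorem~\ref{main} is a consequence of the following
statement, which does not involve a metric.

\begin{Prop}\label{bounded}
Let $\alpha>0$, and let $X$ be a non-uniruled compact K\"ahler manifold of
dimension $n$.
Assume that $(X,\alpha\Gamma)$ is LC for every effective $\Q$-divisor
$\Gamma\sim_{\Q}K_X$.
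Then assertions (1)--(3) of Theorem~\ref{main} hold, with constants depending
only on $n$ and $\alpha$.
\end{Prop}

\begin{proof}
Let $X'$ be a good minimal model. If $K_X$ is nef, then $X$ itself is one
by (A).
Let $g:X'\to Y$ be the fibration onto the canonical model, so that
$K_{X'}\sim_{\Q}g^*A$ for an ample $\Q$-divisor $A$. We put $k=\dim Y$.

By Lemma~\ref{lower}, there is an effective divisor in $|m_0K_{X'}|$.
A multiple of it is a pull-back from $Y$.
So it is equal to $g^*G$ for an effective $\Q$-Cartier $\Q$-divisor
$G\sim_{\Q}m_0A$.
If $k=0$, then $m_0K_{X'}\sim0$ and we are done.
We assume that $k>0$. Lemma~\ref{lower} also gives
\begin{equation}\label{vollower}
A^k\ge m_0^{-k}.
\end{equation}
Our aim is to bound the Cartier index of $G$.

\medskip
\emph{Step 1: discrepancies on the base.}
For a prime divisor $w$ on a birational model of $Y$, we put
\[
a(w)=\inf_E\frac{a_{X'}(E)}{e(E/w)} .
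\]
Here $E$ runs over the prime divisors over $X'$ which dominate $w$, the number
$a_{X'}(E)$ is the log discrepancy, and $e(E/w)$ is the multiplicity of $E$ in
the pull-back of $w$.
Thus $1-a(w)$ is the coefficient of $w$ in the discriminant of $g$.

Let $\Gamma_0\sim_{\Q}A$ be effective, and let $\Gamma\sim_{\Q}K_X$ be the
effective $\Q$-divisor defined by the same pluricanonical form as $g^*\Gamma_0$.
On a common resolution of $X$ and $X'$, the pull-back of $K_X$ is the sum of
the pull-back of $K_{X'}$ and an effective $\Q$-divisor, because $K_{X'}$ is
semiample and $X'$ is terminal. Hence
\[
a_{X'}(E)\ge a_X(E)\ge\alpha\ord_E\Gamma\ge\alpha\ord_E(g^*\Gamma_0)
=\alpha\,e(E/w)\,w(\Gamma_0).
\]
It follows that
\begin{equation}\label{alpha}
a(w)\ge\alpha\,w(\Gamma_0).
\end{equation}

Let $P$ be a prime divisor on $Y$, and let $u_P$ be the denominator of its
coefficient in $G$.
We take a prime divisor $E$ on $X'$ which dominates $P$.
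Since $g^*G$ is integral, $u_P$ divides $e(E/P)$. As $a_{X'}(E)=1$, we obtain
\begin{equation}\label{denominator}
a(P)\le1/u_P .
\end{equation}

\medskip
\emph{Step 2: a KLT boundary.}
We apply the canonical bundle formula \cite[Theorem~0.2]{Ambro}.
It is valid for a K\"ahler total space, since the semipositivity theorem on
which it rests holds there \cite[\S\S3--4]{Fujino}.
It provides a projective resolution $p:Y'\to Y$ and a formula
\[
p^*A\sim_{\Q}K_{Y'}+B'+M',
\]
where $M'$ is nef, and $(Y',B')$ is a sub-KLT pair whose log discrepancies are
the numbers $a(w)$.

The divisor $p^*A+M'$ is nef and big.
By Kodaira's lemma, it is $\Q$-linearly equivalent to an ample $\Q$-divisor
plus an arbitrarily small multiple of a fixed effective divisor.
So there is an effective $\Theta'\sim_{\Q}p^*A+M'$ such that
$(Y',B'+2\Theta')$ is sub-KLT.
We put $\Theta=p_*(B'+\Theta')$. Then
\[
K_Y+\Theta\sim_{\Q}2A,\qquad p^*(K_Y+\Theta)=K_{Y'}+B'+\Theta'.
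\]
By (\ref{denominator}) we have $\Theta\ge\sum_P(1-1/u_P)P\ge0$.
Moreover $a_\Theta(w)=a(w)-w(\Theta')\ge a(w)/2>0$ for all $w$.
Thus $(Y,\Theta)$ is KLT.

\medskip
\emph{Step 3: local volumes.}
Let $w$ be a divisorial valuation whose center is a closed point $y\in Y$.
If $t>0$ and $t^k\vol(w)<A^k$, then a dimension count gives an effective
$\Gamma_0\sim_{\Q}A$ with $w(\Gamma_0)\ge t$.
By (\ref{alpha}), we have $a_\Theta(w)\ge\alpha t/2$. Therefore
\begin{equation}\label{localvol}
(\alpha/2)^kA^k\le\nvol(y,Y,\Theta)\le k^k .
\end{equation}
In particular, $A^k\le(2k/\alpha)^k$.

\medskip
\emph{Step 4: the Cartier index.}
Let $r_y$ be the least positive integer such that $r_yG$ is an integral Cartier
divisor near $y$, and write $r_yG=\operatorname{div}(f)$ there.
We consider the normal cyclic cover $\tilde Y$ of degree $r_y$ obtained by
adjoining $f^{1/r_y}$. Its structure sheaf is
\[
\bigoplus_{j=0}^{r_y-1}\mathcal{O}_Y(\lfloor jG\rfloor)\,f^{j/r_y}.
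\]
For $0<j<r_y$, the $r_y$-th power of a germ at $y$ of the $j$-th summand is not
a unit, since otherwise $jG$ would be principal near $y$.
Hence there is only one point $\tilde y$ over $y$.

The ramification index along $P$ is $u_P$.
Since $\Theta\ge\sum(1-1/u_P)P$, the pull-back of $K_Y+\Theta$ is
$K_{\tilde Y}+\tilde\Theta$ with $\tilde\Theta\ge0$, and
$(\tilde Y,\tilde\Theta)$ is KLT.
By (\ref{vollower}) and (\ref{localvol}),
\[
k^k\ge\nvol(\tilde y,\tilde Y,\tilde\Theta)=r_y\nvol(y,Y,\Theta)
\ge r_y\Bigl(\frac{\alpha}{2m_0}\Bigr)^k .
\]
So there is an integer $r=r(n,\alpha)>0$ such that $H=rG$ is Cartier on $Y$.

\medskip
\emph{Step 5: conclusion.}
The divisors $H$ and $3H-(K_Y+\Theta)$ are ample.
By Koll\'ar's effective base point free theorem \cite{Kollar}, there is an
integer $l=l(n)\ge3$ such that $lH$ is free.
We have $H^i(Y,jlH)=0$ for $i>0$ and $j\ge1$ by the Kawamata--Viehweg vanishing
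theorem.
By Castelnuovo--Mumford regularity, the multiplication
\[
H^0(Y,jlH)\otimes H^0(Y,lH)\to H^0(Y,(j+1)lH)
\]
is surjective for $j\ge n+1$.
Hence the section ring of $L=(n+1)lH$ is generated in degree one, and $L$ is
very ample.

We put $m=(n+1)lrm_0$. Then $mK_{X'}\sim g^*L$, which proves (1), and
$H^0(X,jmK_X)=H^0(Y,jL)$ for all $j\ge0$.
The degree $L^k=m^kA^k$ is a positive integer which is at most
$(2km/\alpha)^k$, and $h^0(Y,L)\le L^k+k$.
This proves (2).
It also shows that $Y$ is a subvariety of bounded degree in a projective space
of bounded dimension, and that the Iitaka volume $A^k$ takes only finitely many
values. This proves (3).
\end{proof}

\end{document}
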